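\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathcal M}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\CZ}{\operatorname{CZ}}

\begin{document}

\title[Finitely many closed characteristics]{Star-shaped domains in $\R^4$ with finitely many closed characteristics are open symplectic ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The boundary of a star-shaped domain in $\R^4$ can carry an ergodic flow with only two closed characteristics. \c{C}ineli, Ginzburg and G\"urel asked whether the interior of a domain with so few closed characteristics must nevertheless be symplectomorphic to an ellipsoid, and remarked that this might depend on the arithmetic of the periods. We prove that in dimension four the answer is always yes. We also show that every contact form on a closed three-manifold with exactly two simple Reeb orbits is a uniform limit of forms strictly contactomorphic to one fixed quotient of an ellipsoid. Following Bramham, we fill the manifold with long pseudoholomorphic cylinders of small energy and convert the energy into pointwise bounds that do not depend on the length. We then integrate these bounds across the flow instead of along it. This produces action-angle coordinates and requires no Liouville condition.
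\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of results}
Let $X\subset\R^4$ be a star-shaped domain, meaning a compact domain whose boundary is smooth and transverse to the radial vector field. The form $\lambda_0=\frac12\sum(x_kdy_k-y_kdx_k)$ restricts to a contact form on $\partial X$. The simple periodic orbits of its Reeb flow are the \emph{closed characteristics} of $\partial X$. If $a/b$ is irrational, the boundary of the ellipsoid
\[
E(a,b)=\Big\{(z_1,z_2)\in\C^2\ \Big|\ \frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}\le1\Big\}
\]
has exactly two closed characteristics, with periods $a$ and $b$.

There are other domains with only two. Katok \cite{Ka} found examples in 1973 whose Reeb flow is ergodic; see also \cite{AGZ}. As closed domains these cannot be symplectomorphic to ellipsoids. A symplectomorphism between interiors, however, need not extend to the boundary. This leaves the following question.

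\begin{quest}\label{Q:main}
If a star-shaped domain $X\subset\R^4$ has finitely many closed characteristics, is its interior symplectomorphic to the interior of an ellipsoid?
\end{quest}

This is the four-dimensional case of a problem raised by \c{C}ineli, Ginzburg and G\"urel at the end of section 1.3 of \cite{CGG}. They note there that the answer may depend on Liouville or Diophantine properties of the periods.

Much is known about the invariants of such a domain. It has exactly two closed characteristics. This was proved by Hofer, Wysocki and Zehnder \cite{HWZ} for strictly convex domains, and by Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL2} in general. The periods, rotation numbers and volume are those of an irrational ellipsoid \cite{CHHL1}, and so is the barcode of symplectic homology \cite{CGG}.

Symplectomorphisms have been harder to come by. The closest result we know of is due to Abbondandolo, Benedetti and Edtmair \cite[Appendix]{ABE}. Using the Anosov--Katok method, they construct particular domains with two closed characteristics and a dense orbit whose interiors are ellipsoids. Such examples come with a sequence of approximating ellipsoids by construction. The difficulty in question \ref{Q:main} is to find such a sequence knowing only the number of closed orbits.

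We answer the question for all periods, and for a somewhat larger class of domains. The boundary of a compact domain is of \emph{contact type} if some Liouville vector field defined near it points transversally outwards.

\begin{theorem}\label{T:main}
Let $X\subset\R^4$ be a compact domain with smooth connected boundary of contact type, for example a star-shaped domain. Suppose that $\partial X$ has finitely many closed characteristics. Then $\Int X$ is symplectomorphic to $\Int E(a,b)$, where $a$ and $b$ are the periods of the two closed characteristics.
\end{theorem}

This classifies the domains in question.

\begin{corollary}\label{C:class}
Two domains as in theorem \ref{T:main} have symplectomorphic interiors if and only if they have the same pair of periods. The Gromov width and the cylindrical capacity of the interior both equal the smaller period.
\end{corollary}

\begin{proof}
By Gromov's non-squeezing theorem both capacities of $\Int E(a,b)$ equal $\min(a,b)$. This number and the volume $ab/2$ determine $\{a,b\}$.
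\end{proof}

Theorem \ref{T:main} is deduced from an approximation theorem for contact forms. It also applies, for instance, to Finsler metrics on $S^2$ with two closed geodesics.

\begin{theorem}\label{T:approx}
Let $\lambda$ be a contact form with exactly two simple Reeb orbits on a closed connected three-manifold $Y$. Then there exist an irrational ellipsoid $E(a,b)$, a finite cyclic group $G$ of diagonal unitary matrices acting freely on $\partial E(a,b)$, and diffeomorphisms $\Psi_n:Y\to\partial E(a,b)/G$ such that
\[
\Psi_n^*\lambda_0=f_n\lambda,
\]
where the smooth functions $f_n$ converge uniformly to $1$.
\end{theorem}

For irrational pseudo-rotations of the disk, Bramham \cite{Br2} proved $C^0$-approximation by smooth conjugates of rational rotations. His approximating maps need not preserve area. For theorem \ref{T:main} it is essential that the maps $\Psi_n$ preserve the contact structure.

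\begin{remark}
The ergodic examples show that theorem \ref{T:main} fails for the closed domains, and that one cannot ask for $f_n\equiv1$ in theorem \ref{T:approx}.
\end{remark}

\begin{remark}
For star-shaped domains with nondegenerate Reeb flow, the interior determines the periods of all closed orbits with their multiplicities \cite{CFHW}. Hence such a domain has finitely many closed characteristics if and only if its interior is symplectomorphic to an open irrational ellipsoid.
\end{remark}

Our proof uses positivity of intersections, so it does not address the problem of \cite{CGG} in higher dimensions. We also leave open whether nondegeneracy can be dropped from the last remark.

\begin{quest}
If the interior of a star-shaped domain in $\R^4$ is symplectomorphic to an open irrational ellipsoid, does its boundary have only two closed characteristics?
\end{quest}

\subsection{Using small energy across the flow}
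The starting point is Bramham's proof \cite{Br1} that pseudo-rotations of the disk with sufficiently Liouvillean rotation number $\alpha$ are $C^0$-rigid. He fills the disk with Floer cylinders of period $q$ and energy proportional to the fractional part $\{q\alpha\}$. An interpolation inequality, with a constant independent of $q$, shows that the circles on these cylinders are almost orbits. He then compares them with true orbits by Gronwall's inequality. This last step loses a factor $e^{Cq}$, and the Liouville condition is there to absorb it.

We keep the first two steps and replace the third. Let $\lambda$ be a contact form on $S^3$ with two simple orbits $\gamma_1,\gamma_2$, of periods $a,b$, and put $\alpha=a/b$. After a small change of $\lambda$, the complement of the orbits is foliated by projections of holomorphic cylinders
\[
(\sigma,v):\R\times\R/qa\Z\to\R\times S^3
\]
which join a cover of $\gamma_2$ to a cover of $\gamma_1$. The energy density is $\Delta\sigma$ and the energy is $\epsilon=b\{q\alpha\}$. We prove that
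\[
\int_\R\max_t\Delta\sigma(s,t)\,ds\le C\epsilon
\]
with $C$ independent of $q$.

The contact planes cut each cylinder in Legendrian arcs, which are graphs over the $s$-axis. By the inequality, transport along an entire arc changes the value of $\lambda$ on a vector tangent to the cylinder by a factor $1+O(\epsilon)$. The period $q$ does not enter, because we never travel around the cylinder.

After straightening the arcs near their ends, we label each by its endpoints $\hat x\in\gamma_1=\R/a\Z$ and $\hat y\in\gamma_2=\R/b\Z$. These turn out to be coordinates on the space of arcs, so that
\[
\lambda=A\,d\hat x+B\,d\hat y .
\]
The transport estimate gives $A+B=1+O(\epsilon)$. In the coordinates $\hat x$, $\hat y$ and $B/(A+B)$, the form $\lambda/(A+B)$ is exactly the contact form of the ellipsoid.

\section{Preliminaries}\label{S:prelim}

On $\Sigma=\partial E(a,b)$ we use the coordinates $(x,y)\in\T:=\R/a\Z\times\R/b\Z$ and $\rho\in[0,1]$ given by
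\[
z_1=\sqrt{a(1-\rho)/\pi}\;e^{2\pi ix/a},\qquad z_2=\sqrt{b\rho/\pi}\;e^{2\pi iy/b}.
\]
The contact form and its Reeb field are then
\begin{equation}\label{E:model}
\lambda_0=(1-\rho)\,dx+\rho\,dy,\qquad R_0=\partial_x+\partial_y ,
\end{equation}
and the closed orbits are $\{\rho=0\}$ and $\{\rho=1\}$. The torus $\T$ acts on $\Sigma$ by translation of $(x,y)$, that is, by diagonal unitary matrices.

We use the following known results. Part (a) is the main theorem of \cite{CHHL2}. Part (b) consists of theorems 1.2 and 1.5, corollary 1.3 and remark 1.9 in \cite{CHHL1}.

\begin{theorem}[Cristofaro-Gardiner, Hryniewicz, Hutchings, Liu]\label{T:known}
Let $\lambda$ be a contact form on a closed connected three-manifold $Y$, and let $\xi=\ker\lambda$.
\begin{enumerate}
\item[(a)] If $c_1(\xi)$ is torsion, there are two or infinitely many simple Reeb orbits.
\item[(b)] Suppose there are exactly two, with periods $a$ and $b$. Then both are irrationally elliptic, and $Y$ is $S^3$ or a lens space. If $Y=S^3$, then $\xi$ is tight, the orbits have linking number $1$ and self-linking numbers $-1$, and their rotation numbers in the Seifert framings are $a/b$ and $b/a$.
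\end{enumerate}
\end{theorem}

Let $(Y,\lambda)$ be as in theorem \ref{T:approx}. Let $S\cong S^3$ be the universal cover of $Y$ and $G$ the cyclic deck group. We write $\lambda$ and $\xi$ also for the lifts to $S$. The lifted flow has finitely many simple orbits, hence exactly two. Call them $\gamma_1$ and $\gamma_2$; each is $G$-invariant. Let $a,b$ be their periods, and put
\[
\alpha=a/b,\qquad S^\circ=S\setminus(\gamma_1\cup\gamma_2).
\]
The following standard normal form is proved in appendix \ref{S:normal}.

\begin{lemma}\label{L:normal}
There are disjoint $G$-invariant neighborhoods $N_1,N_2$ of $\gamma_1,\gamma_2$, identified with the subsets $\{\rho<\rho_0\}$ and $\{\rho>1-\rho_0\}$ of $\Sigma$, such that:
\begin{enumerate}
\item[(i)] $\lambda=g\lambda_0$ on $N_k$, where $g-1$ vanishes on the core circle $\gamma_k$ together with its first and second derivatives.
\item[(ii)] $G$ acts on each $N_k$ by translations of $(x,y)$.
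\item[(iii)] The degree of $y$ on a loop in $N_1\setminus\gamma_1$ is its linking number with $\gamma_1$. The degree of $x$ on a loop in $N_2\setminus\gamma_2$ is its linking number with $\gamma_2$.
\end{enumerate}
\end{lemma}

On $N_1\setminus\gamma_1$ and $N_2\setminus\gamma_2$ respectively, consider the multivalued functions
\begin{equation}\label{E:F}
F_1=\tfrac12\log\rho+\tfrac{2\pi i}{b}(y-x),\qquad F_2=\tfrac12\log(1-\rho)+\tfrac{2\pi i}{a}(x-y).
\end{equation}
They are constant along $R_0$. Requiring $dF_k|_\xi$ to be complex linear defines a complex structure on $\xi$ which is compatible with $d\lambda_0$ and invariant under translations. It extends smoothly over $\gamma_1$ because $z_2\,dF_1=dz_2-\frac{2\pi i}{b}z_2\,dx$, and likewise over $\gamma_2$. After shrinking the $N_k$, extend it to a $G$-invariant compatible complex structure $j$ on $\xi$. We keep $j$ fixed.

The arithmetic of $\alpha$ enters only through the next definition.

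\begin{definition}
An integer $q\ge1$ is a \emph{record} if $\{q\alpha\}<\{m\alpha\}$ for all $1\le m<q$. For a record $q$ put
\[
p=\lfloor q\alpha\rfloor,\qquad T=qa,\qquad \epsilon=qa-pb=b\{q\alpha\}.
\]
\end{definition}

Since $\alpha$ is irrational there are infinitely many records, and $\epsilon\to0$ along them. We only consider records with $\epsilon<\min(a,b)$ and $T>2$.

Let $\lambda'=f\lambda$, $f>0$, be a contact form which equals $\lambda_0$ near $\gamma_1\cup\gamma_2$. Let $R'$ be its Reeb field and $\Pi:TS\to\xi$ the projection along $R'$. On $\R\times S$, with first coordinate $\sigma$, define $J$ by $J\partial_\sigma=R'$ and $J|_\xi=j$. A map $u=(\sigma,v):\R\times\R/T\Z\to\R\times S$ is $J$-holomorphic when
\begin{equation}\label{E:CR}
v^*\lambda'=\sigma_s\,dt-\sigma_t\,ds,\qquad \Pi v_t=j\,\Pi v_s .
\end{equation}
It follows that $v^*d\lambda'=\Delta\sigma\,ds\wedge dt$ with $\Delta\sigma=d\lambda'(\Pi v_s,j\Pi v_s)\ge0$.

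Let $\M(\lambda',q)$ be the set of finite energy solutions with a positive end at the $q$-fold cover $\gamma_1^q$ as $s\to+\infty$, and a negative end at $\gamma_2^p$ as $s\to-\infty$. Each solution has bounded derivative, and $\nabla\sigma\to(1,0)$ as $s\to+\infty$. We normalize the $s$-coordinate so that half of $\int\Delta\sigma$ lies in $\{s<0\}$.

\begin{theorem}\label{T:foliation}
Let $q$ be a record. There are $G$-invariant forms $\lambda'=f\lambda$ as above, with $f$ arbitrarily $C^2$-close to $1$, for which the solutions $(\sigma,v)\in\M(\lambda',q)$ have the following properties.
\begin{itemize}
\item \textbf{Filling:} The maps $v$ are injective immersions, and their images are the leaves of a smooth $G$-invariant foliation of $S^\circ$. Each loop $v(s,\cdot)$ has linking number $p$ with $\gamma_1$ and $q$ with $\gamma_2$.
\item \textbf{Energy:} $\int\Delta\sigma\,ds\,dt=\epsilon$.
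\item \textbf{Compactness:} The maps $v$ form a compact set in $C^\infty_{\rm loc}$. The loops $v(s,\cdot)$ approach $\gamma_1$ as $s\to+\infty$ and $\gamma_2$ as $s\to-\infty$, uniformly over this set.
\end{itemize}
\end{theorem}

We call the leaves \emph{pages}. Theorem \ref{T:foliation} is proved in section \ref{S:foliation}. We also need two elementary inequalities, proved in appendix \ref{S:ineq}. Here $\dbar=\frac12(\partial_s+i\partial_t)$.

\begin{lemma}\label{L:mean}
Let $\zeta$ be a smooth complex function on the closed disk $B_r$ of radius $r$ about $0$, with $|\dbar\zeta|\le Kr^{-1}|\zeta|$. Then
\[
|\zeta(0)|^2\le\frac{e^{8K}}{\pi r^2}\int_{B_r}|\zeta|^2 .
\]
\end{lemma}

The second one plays the role of the interpolation inequality in \cite{Br1}.

\begin{lemma}\label{L:interp}
There is a constant $c$, independent of $T$, with the following property. If $h:\R\times\R/T\Z\to\C$ is smooth and bounded, $h\to1$ as $s\to+\infty$, and $\dbar h\in L^1\cap L^\infty$, then
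\[
\|h-1\|_{L^\infty}\le c\Big(\|\dbar h\|_{L^1}^{1/2}\|\dbar h\|_{L^\infty}^{1/2}+T^{-1}\|\dbar h\|_{L^1}\Big).
\]
\end{lemma}

\section{Proof of the approximation theorem}\label{S:approx}

Theorem \ref{T:approx} follows from the next statement by passing to the quotient. We regard $G$ as a subgroup of $\T$ through its action on $N_1$.

\begin{theorem}\label{T:quant}
There is a constant $C$ such that for every sufficiently large record $q$ there is a $G$-equivariant diffeomorphism $\Psi:S\to\Sigma$ with
\[
\Psi^*\lambda_0=e^{\psi}\lambda,\qquad \|\psi\|_{C^0}\le C\{q\alpha\}.
\]
\end{theorem}

\begin{proof}
Let $q$ be a large record. Take $\lambda'=f\lambda$ from theorem \ref{T:foliation}, with $|\log f|\le\epsilon$ and with $f$ in a fixed small $C^2$-neighborhood of $1$. It suffices to prove the statement with $\lambda'$ in place of $\lambda$. The letter $C$ denotes constants which do not depend on $q$, on $\lambda'$, or on the solution considered. There are five steps.

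\medskip
\textbf{Step 1: Estimates independent of the period.}
We claim that if $\epsilon$ is small, every $(\sigma,v)\in\M(\lambda',q)$ satisfies
\begin{equation}\label{E:est}
\|\nabla\sigma-(1,0)\|_{L^\infty}\le C\epsilon,\qquad \int_\R\max_t\Delta\sigma(s,t)\,ds\le C\epsilon .
\end{equation}

Fix once and for all a complex linear trivialization $(\xi,j)\to\C$. Extend it to a complex $1$-form $\eta$ on $S$ by $\eta(R')=0$. Since $\lambda'$ is $C^2$-close to $\lambda$, the field $R'$ and the form $\eta$ are uniformly bounded in $C^1$. Put $\zeta=\eta(v_s)$. By \eqref{E:CR},
\[
v^*\eta=\zeta\,(ds+i\,dt),\qquad C^{-1}|\zeta|^2\le\Delta\sigma\le C|\zeta|^2 .
\]
Let
\[
\Lambda=\sup\big(|\nabla\sigma|+|\zeta|\big)\in[1,\infty).
\]
The form $d\eta$ is a combination of $\lambda'\wedge\eta$, $\lambda'\wedge\bar\eta$ and $\eta\wedge\bar\eta$ with uniformly bounded coefficients. Since $v^*d\eta=2i\,\dbar\zeta\,ds\wedge dt$, we get
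\[
|\dbar\zeta|\le C\Lambda|\zeta| .
\]
Apply lemma \ref{L:mean} on disks of radius $1/\Lambda\le1$, which are embedded because $T>2$. This gives
\begin{equation}\label{E:pointwise}
\Delta\sigma(s,t)\le C\Lambda^2\int_{[s-1,s+1]\times\R/T\Z}\Delta\sigma\ \le\ C\Lambda^2\epsilon .
\end{equation}
The function $h=\sigma_s-i\sigma_t$ satisfies $\dbar h=\frac12\Delta\sigma$. By lemma \ref{L:interp} and \eqref{E:pointwise},
\begin{equation}\label{E:h}
\|h-1\|_{L^\infty}\le C\Lambda\epsilon .
\end{equation}
Combining \eqref{E:pointwise} and \eqref{E:h} we find $\Lambda\le1+C\Lambda(\epsilon+\epsilon^{1/2})$. Therefore $\Lambda\le2$ once $\epsilon$ is small. Now \eqref{E:h} is the first inequality in \eqref{E:est}. The second follows by integrating the first inequality of \eqref{E:pointwise} over $s$.

From now on $q$ and $\lambda'$ are fixed, with $\epsilon$ so small that $\sigma_s\ge\frac12$ and $|\sigma_t|\le\frac12$.

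\medskip
\textbf{Step 2: The characteristic foliation of the pages.}
By \eqref{E:CR} the form $v^*\lambda'$ has no zeros. So the pages are transverse to $\xi$, and intersecting them with $\xi$ gives a smooth $G$-invariant Legendrian foliation $\mathcal L$ of $S^\circ$. On a page it is spanned by
\[
V=\partial_s+\frac{\sigma_t}{\sigma_s}\,\partial_t .
\]
Thus each leaf of $\mathcal L$ is a graph over the whole $s$-axis. We orient it by decreasing $s$, so that it runs from $\gamma_1$ to $\gamma_2$.

Given a leaf $\ell$ of a Legendrian foliation, call a section $W$ of $TS/T\ell$ along $\ell$ \emph{parallel} if it is invariant under the linearized holonomy. The function $\lambda'(W)$ on $\ell$ is well defined. By Cartan's formula,
\[
L_V(v^*\lambda')=\iota_V(\Delta\sigma\,ds\wedge dt)=\frac{\Delta\sigma}{\sigma_s}\,v^*\lambda' .
\]
A parallel section for $\mathcal L$ which is tangent to the page at one point is tangent to it everywhere. If moreover $\lambda'(W)=1$ at one point, then \eqref{E:est} gives
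\begin{equation}\label{E:holonomy}
|\log\lambda'(W)|\le2\int_\R\max_t\Delta\sigma\,ds\le C\epsilon\qquad\text{on all of }\ell .
\end{equation}

Next we describe the ends. By compactness there is $s_0$ such that every $v$ maps $\{s\ge s_0\}$ into the part of $N_1$ where $\lambda'=\lambda_0$. There $dF_1$ annihilates $R'$ and is complex linear on $\xi$. So $F_1\circ v$ is a multivalued holomorphic function of $w=s+it$. Along a loop $v(s,\cdot)$ the coordinate $x$ increases by $qa$, and $y$ increases by $pb$ by lemma \ref{L:normal}(iii). Hence
\[
P=F_1\circ v+\mu w,\qquad \mu=\frac{2\pi\epsilon}{bT}\in\Big(0,\frac{2\pi}{T}\Big),
\]
is single valued.

We have $|e^P|\le e^{\mu s}$. So in the coordinate $e^{-2\pi w/T}$ the function $e^P$ has a removable singularity at the origin. It does not vanish there, because it has a single valued logarithm on the punctured disk. Thus $P$ extends holomorphically, and $dP/dw$ vanishes at the origin. By the Schwarz lemma,
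\[
\Big|\frac{dP}{dw}\Big|\le e^{-2\pi(s-s_0)/T}\max_{s=s_0}\Big|\frac{dP}{dw}\Big| .
\]
The maximum is bounded over all pages, by compactness. Therefore
\begin{equation}\label{E:ends}
\frac{d}{dw}(F_1\circ v)\to-\mu\quad\text{as }s\to+\infty,\ \text{uniformly over all pages.}
\end{equation}
The same argument, using $\epsilon<a$, shows that $\frac{d}{dw}(F_2\circ v)\to2\pi\epsilon/(aT)$ uniformly as $s\to-\infty$.

By compactness, points of $S^\circ$ close to $\gamma_1$ have large $s$, and points close to $\gamma_2$ have large $-s$. We conclude that there are $\delta_0,c_1>0$, which may depend on $q$ and $\lambda'$, such that on $\{0<\rho\le\delta_0\}\subset N_1$ and on $\{1-\delta_0\le\rho<1\}\subset N_2$:
\begin{enumerate}
\item[(E1)] $\lambda'=\lambda_0$, and $d\rho>0$ on the oriented leaves of $\mathcal L$;
\item[(E2)] $|(dy-dx)(W)|\le c_1|\lambda'(W)|$ for every vector $W$ tangent both to a page and to a level set of $\rho$.
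\end{enumerate}
Indeed, near $\gamma_1$ the derivative of $\operatorname{Re}F_1=\frac12\log\rho$ along $V$ tends to $-\mu$, which gives (E1). By \eqref{E:ends} the level curves of $\rho\circ v$ have tangent vectors $\partial_t+o(1)\partial_s$. On these vectors $\lambda'\ge\frac14$ and $d\operatorname{Im}F_1$ is bounded, which gives (E2). The other end is identical.

\medskip
\textbf{Step 3: Straightening the ends.}
We construct a nowhere zero $G$-invariant Legendrian vector field $Z$ on $S^\circ$ such that:
\begin{enumerate}
\item[(Z1)] $Z=\partial_\rho$ near $\gamma_1$ and $\gamma_2$, and every orbit of $Z$ runs from $\gamma_1$ to $\gamma_2$;
\item[(Z2)] every orbit of $Z$ carries a parallel section $W$ with $e^{-C\epsilon}\le\lambda'(W)\le e^{C\epsilon}$ along the whole orbit.
\end{enumerate}

Let $Z_0$ be a $G$-invariant vector field which spans $\mathcal L$ positively and has $d\rho(Z_0)=1$ on the two regions in (E1). For $0<\delta'<\delta<\delta_0$ put
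\[
Z=\chi Z_0+(1-\chi)\partial_\rho .
\]
Here $\chi:S\to[0,1]$ equals $1$ outside $\{\rho<\delta\}\cup\{\rho>1-\delta\}$, depends only on $\rho$ inside these tubes, and vanishes for $\rho\le\delta-\delta'$ and for $\rho\ge1-\delta+\delta'$. The field $\partial_\rho$ is Legendrian by \eqref{E:model}, and $d\rho(Z)=1$ in the tubes. By (E1), each leaf of $\mathcal L$ crosses each of the tori $\{\rho=\delta\}$ and $\{\rho=1-\delta\}$ exactly once. This proves (Z1).

Given an orbit, let $W$ be the vector at its intersection with $\{\rho=\delta\}$ which is tangent to this torus and to the page and has $\lambda'(W)=1$. Extend $W$ to a parallel section. Between the two tori \eqref{E:holonomy} applies. In the tubes, represent $W$ by vectors tangent to the level sets of $\rho$, so that
\begin{equation}\label{E:lambdaW}
\lambda'(W)=dx(W)+\rho\,(dy-dx)(W).
\end{equation}
By (E2) and \eqref{E:holonomy}, the components $dx(W)$ and $dy(W)$ on the two tori are bounded independently of $\delta$ and of the orbit. Fix $\delta$ so small that, with these components frozen, \eqref{E:lambdaW} varies by at most $\epsilon$ across each tube.

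In a tube, $Z$ defines an ordinary differential equation on $\T$ with time $\rho$. Its right hand side is bounded in $C^1(\T)$ independently of $\delta'$, and vanishes outside a time interval of length $\delta'$. So the components of $W$ change by $O(\delta')$ in the tube, uniformly over all orbits. For small $\delta'$ we obtain (Z2).

\medskip
\textbf{Step 4: Action-angle coordinates on $S^\circ$.}
By (Z1) the space $Q$ of orbits of $Z$ is a torus, and $S^\circ\cong Q\times(0,1)$. Define smooth maps
\[
\hat x:Q\to\R/a\Z,\qquad\hat y:Q\to\R/b\Z
\]
by letting $\hat x$ be the value of $x$ on the orbit near $\gamma_1$, and $\hat y$ the value of $y$ near $\gamma_2$.

Since $\lambda'(Z)=0$, the form $\lambda'$ is a family $\beta_\tau$, $\tau\in(0,1)$, of $1$-forms on $Q$. The contact condition says that $\beta_\tau\wedge\partial_\tau\beta_\tau\ne0$. So at each point of $Q$ the covector $\beta_\tau$ turns with nonzero angular velocity. By \eqref{E:model} it tends to $d\hat x$ as $\tau\to0$ and to $d\hat y$ as $\tau\to1$.

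A parallel section is the same as a tangent vector to $Q$. By (Z2), the path $\beta_\tau$ and its two limits lie in the open half plane of covectors positive on $W$. The total angle of turning is therefore strictly between $0$ and $\pi$. It follows that $d\hat x$ and $d\hat y$ are linearly independent, that
\[
\lambda'=A\,d\hat x+B\,d\hat y\qquad\text{with }A,B>0,
\]
and that $\hat\rho=B/(A+B)$ maps each orbit diffeomorphically onto $(0,1)$. The three numbers $\lambda'(W)$, $d\hat x(W)$ and $d\hat y(W)$ lie in $[e^{-C\epsilon},e^{C\epsilon}]$. Hence
\begin{equation}\label{E:AB}
|\log(A+B)|\le2C\epsilon .
\end{equation}

The map $(\hat x,\hat y):Q\to\T$ is a local diffeomorphism, hence a covering. We show that it has degree one. Viewed as a map on $S^\circ$, $\hat y$ extends continuously to $S\setminus\gamma_1$ and has degree one on $\gamma_2$. Since $\gamma_2$ links $\gamma_1$ once, the degree of $\hat y$ on any loop is its linking number with $\gamma_1$. By lemma \ref{L:normal}(iii),
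\begin{equation}\label{E:k}
\hat x=x,\qquad\hat y=y+k(x,y)\qquad\text{near }\gamma_1,
\end{equation}
with a real valued function $k$ on $\T$. So the covering is a diffeomorphism, and $1+k_y>0$. In the same way $\hat x-x$ lifts to a real valued function near $\gamma_2$.

We have shown that $\Psi^\circ=(\hat x,\hat y,\hat\rho)$ is a diffeomorphism from $S^\circ$ onto $\{0<\rho<1\}\subset\Sigma$, and
\begin{equation}\label{E:pull}
(\Psi^\circ)^*\lambda_0=(1-\hat\rho)\,d\hat x+\hat\rho\,d\hat y=\frac{\lambda'}{A+B}.
\end{equation}

Each $g\in G$ preserves $Z$ and acts on the $N_k$ by translations. So it changes $\hat x$ and $\hat y$ by constants and preserves $A$ and $B$. By \eqref{E:k} the function $k\circ g-k$ on $\T$ is constant. It has mean zero, so it vanishes. Thus $g$ translates $(\hat x,\hat y)$ by the same vector as it translates $(x,y)$ on $N_1$, and by symmetry the same is true on $N_2$. In particular $\Psi^\circ$ is equivariant.

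\medskip
\textbf{Step 5: Extension over the closed orbits.}
The map $\Psi^\circ$ need not extend smoothly, so we modify it near $\gamma_1$. For $\tau\in[0,1]$ and small $\rho>0$ define
\[
B_\tau=\frac{\rho}{1+\tau k_y},\qquad A_\tau=1-\rho-\tau k_xB_\tau,\qquad
\Phi_\tau=\Big(x,\ y+\tau k,\ \frac{B_\tau}{A_\tau+B_\tau}\Big).
\]
Then $\lambda_0=A_\tau\,dx+B_\tau\,d(y+\tau k)$. So $\Phi_\tau$ is an isotopy of contact embeddings from the inclusion to $\Phi_1=\Psi^\circ$. Evaluating $\lambda_0$ on $\partial_\tau\Phi_\tau$ shows that its contact Hamiltonian is $\rho\,\nu_\tau(x,y)$, where $\nu_\tau(x,y+\tau k(x,y))=k(x,y)$. The functions $\nu_\tau$ are smooth and $G$-invariant.

For small $\kappa>0$ put $H=\chi(\rho)\,\rho\,\nu_\tau(x,y)$, where now $\chi$ takes values in $[0,1]$, vanishes for $\rho\le\kappa$ and equals $1$ for $\rho\ge2\kappa$. Its contact vector field $X_H$ is determined by $\lambda_0(X_H)=H$ and $\iota_{X_H}d\lambda_0=dH(R_0)\lambda_0-dH$. Evaluating the latter equation on $\partial_y$, and using Cartan's formula, we get
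\[
d\rho(X_H)=\rho\,(H_x+H_y)-H_y,\qquad L_{X_H}\lambda_0=(H_x+H_y)\,\lambda_0 .
\]
No derivative of $\chi$ occurs here. So $|d\rho(X_H)|$ and $|H_x+H_y|$ are at most $c_2\rho$, with $c_2$ independent of $\kappa$.

It follows that $\rho$ changes by a factor at most $e^{c_2}$ along the flow. The time-one map $\Phi'$ is therefore defined on a neighborhood of $\gamma_1$ which does not depend on $\kappa$. It is equivariant, it is the identity near $\gamma_1$, and it equals $\Psi^\circ$ where $\rho\ge2e^{c_2}\kappa$. On the remaining region $\Phi'^*\lambda_0=e^{O(\kappa)}\lambda_0$.

Replace $\Psi^\circ$ by $\Phi'$ near $\gamma_1$, and proceed symmetrically near $\gamma_2$. For small $\kappa$, by \eqref{E:AB} and \eqref{E:pull}, we obtain a smooth equivariant map $\Psi:S\to\Sigma$ with $\Psi^*\lambda_0=e^\psi\lambda'$ and $|\psi|\le C\epsilon$. It pulls back a contact form to a contact form, so it is a local diffeomorphism. As $S$ is closed and connected and $\Sigma$ is simply connected, $\Psi$ is a diffeomorphism.
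\end{proof}

\section{Proof of theorem \ref{T:main}}\label{S:main}

We exhaust $\Int X$ by embedded ellipsoids and then match up the embeddings. The matching argument is of a familiar type. Write $E_c=E(ca,cb)$. We use two known theorems.

\begin{enumerate}
\item[(GM)] (Gromov, McDuff; \cite[Theorem 9.4.2]{MS}.) Let $M$ be a connected symplectic four-manifold containing no symplectic sphere of self-intersection $-1$. Let $\theta:\R^4\setminus D\to M\setminus K$ be a symplectomorphism, where $D$ is compact and star-shaped and $K$ is compact. Then for every neighborhood $U$ of $K$ there is a symplectomorphism $M\to\R^4$ equal to $\theta^{-1}$ outside $U$.
\item[(M)] (McDuff \cite[Corollary 1.6]{Mc}; see also \cite{CG}.) The space of symplectic embeddings of a closed four-dimensional ellipsoid into an open one is path connected whenever it is nonempty.
\end{enumerate}

\begin{proof}[Proof of theorem \ref{T:main}]
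Let $\lambda$ be the contact form induced on $Y=\partial X$ by the Liouville field. Since $\xi\oplus\C\cong T\R^4|_Y$, we have $c_1(\xi)=0$. By theorem \ref{T:known} there are exactly two simple orbits, and $Y$ is $S^3$ or a lens space. By Hantzsche's theorem \cite{Ha}, the torsion of $H_1$ of a closed three-manifold embedded in $\R^4$ is a direct sum of two isomorphic groups. So $Y=S^3$, and theorem \ref{T:approx} applies with $G$ trivial and $a,b$ the two periods.

The Liouville flow identifies a collar of $Y$ in $X$ with $((r_0,1]\times Y,d(r\lambda))$. Let $M=X\cup([1,\infty)\times Y)$. The intersection form of $M$ vanishes, because $X\subset\R^4$. Identify $\R^4\setminus\{0\}$ with $((0,\infty)\times\Sigma,d(r\lambda_0))$, so that $\R^4\setminus E_c=\{r>c\}$.

Suppose that $\Psi:Y\to\Sigma$ is a diffeomorphism with $\Psi^*\lambda_0=f\lambda$, and that $c\min f>r_0$. The map
\[
(r,m)\mapsto\big(r/f(m),\Psi(m)\big)
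\]
is a symplectomorphism from $\{r>cf\}\subset M$ onto $\R^4\setminus E_c$. The same holds with $c$ replaced by a slightly smaller number. Applying (GM) to this smaller number, we see that $M\setminus\{r>cf\}$ is the image of a symplectic embedding of $E_c$.

Fix a strictly increasing sequence $c_n\to1$ in $(r_0,1)$. By theorem \ref{T:approx} we can choose conformal factors $f_n\to1$ so close to $1$ that $r_0<c_nf_n<c_{n+1}f_{n+1}<1$ for all $n$. We obtain symplectic embeddings $\phi_n:E_{c_n}\to\Int X$ whose images $K_n$ satisfy
\[
K_n\subset\Int K_{n+1},\qquad\bigcup_nK_n=\Int X .
\]

We now construct symplectomorphisms $\theta_n:E_{c_n}\to K_n$, each extending the previous one. Put $\theta_1=\phi_1$. Given $\theta_n$, the embedding $\phi_{n+1}^{-1}\theta_n:E_{c_n}\to\Int E_{c_{n+1}}$ is isotopic to the inclusion through symplectic embeddings, by (M). Since $E_{c_n}$ is simply connected, this isotopy extends to a compactly supported Hamiltonian isotopy of $\Int E_{c_{n+1}}$. Its time-one map $g_n$ equals $\phi_{n+1}^{-1}\theta_n$ on $E_{c_n}$. So $\theta_{n+1}=\phi_{n+1}g_n$ extends $\theta_n$ and has image $K_{n+1}$.

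The union of the maps $\theta_n$ is a symplectomorphism $\Int E(a,b)\to\Int X$.
\end{proof}

\section{Proof of theorem \ref{T:foliation}}\label{S:foliation}

The cylinders come from the $U$-map in embedded contact homology (ECH). This way of obtaining foliations is due to Hutchings and Taubes \cite{HT} and was developed in \cite{CHP}. It rests on the work of Hofer, Wysocki and Zehnder \cite{HWZ2,HWZ3}. We give the argument because we need prescribed asymptotics and a prescribed $j$.

\subsection{From records to action gaps}
If $d>1$ divided $p$ and $q$, then $\{(q/d)\alpha\}=\{q\alpha\}/d$. So $p$ and $q$ are coprime. Moreover,
\begin{equation}\label{E:gap}
ma+nb\notin(pb,qa)\qquad\text{for all integers }m,n\ge0 .
\end{equation}
Otherwise $1\le q-m\le q$ and $0<(q-m)\alpha-n<\{q\alpha\}$, which is impossible for a record. List the numbers $ma+nb$ in increasing order as $0=L_0<L_1<\cdots$. By \eqref{E:gap} there is an index $k$ with $L_k=qa$ and $L_{k-1}=pb$.

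We recall what we need about ECH with $\Z/2$ coefficients, for a nondegenerate contact form on the tight three-sphere and generic $J$. See \cite{Hu}, in particular proposition 3.7 and sections 3.7, 3.8 and 4.1.
\begin{enumerate}
\item[(H1)] The complex is generated by finite sets of simple orbits with multiplicities, where hyperbolic orbits have multiplicity one. The homology has one generator $\omega_k$ in each degree $2k\ge0$, and $U\omega_k=\omega_{k-1}$ for $k\ge1$.
\item[(H2)] The least action $c_k(\lambda)$ needed to represent $\omega_k$ satisfies $c_k(f\lambda)\le(\max f)\,c_k(\lambda)$.
\item[(H3)] The chain map $U$ does not increase action. It counts holomorphic currents which consist of covers of trivial cylinders and an embedded curve of Fredholm index $2$.
\item[(H4)] The degree of a generator depends only on its multiplicities and on the linking, self-linking and rotation numbers of its orbits. On $\Sigma$ the generator of action $L_k$ has degree $2k$.
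\end{enumerate}

\subsection{The form $\lambda'$}
Put $L=\max(qa,c_k(\lambda))+1$. In lemma \ref{L:normal}, cut off $g-1$ at a small scale around $\gamma_1\cup\gamma_2$, using a function of $\rho$. Since the $2$-jet of $g-1$ vanishes there, this is an arbitrarily $C^2$-small $G$-invariant change of $\lambda$. The new form equals $\lambda_0$ on two thin closed tubes. These tubes are invariant under its Reeb flow and contain no closed orbits other than covers of their cores. A generic $C^\infty$-small rescaling on $Y$, trivial on the images of the tubes, makes the form nondegenerate. Its lift is $\lambda'=f\lambda$.

If $f$ is sufficiently $C^2$-close to $1$, every closed orbit of $\lambda'$ of period at most $L$ covers $\gamma_1$ or $\gamma_2$. Indeed, as $f\to1$ the Reeb fields converge in $C^1$. So any sequence of such orbits subconverges to a cover of some $\gamma_i$. That cover is nondegenerate and is also an orbit of $\lambda'$, so by the implicit function theorem the subsequence eventually coincides with it. By (H2) we may also assume $c_k(\lambda')<L$.

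The orbits $\gamma_1,\gamma_2$ have the same periods and rotation numbers for $\lambda'$ as for $\lambda$. As the self-linking numbers are $-1$, the rotation numbers in a global trivialization of $\xi$ are $1+\alpha$ and $1+1/\alpha$. Since $q-1<p/\alpha<q$, in this trivialization
\begin{equation}\label{E:CZ}
\CZ(\gamma_1^q)=2(p+q)+1,\qquad\CZ(\gamma_2^p)=2(p+q)-1 .
\end{equation}

\subsection{The pseudoholomorphic curves}
We use the standard asymptotic bounds from \cite{HWZ2}, \cite{Si} and \cite[Section 5.1]{Hu}. Let $\gamma$ be an orbit with irrational rotation number $\vartheta$ in its Seifert framing. Consider ends at $\gamma^m$ which are not contained in $\R\times\gamma$, and their slices at large $|\sigma|$.
\begin{enumerate}
\item[(W1)] A positive end links $\gamma$ at most $\lfloor m\vartheta\rfloor$ times, and a negative end at least $\lceil m\vartheta\rceil$ times.
\item[(W2)] Two such ends of distinct simple curves link each other at most $m\lfloor m\vartheta\rfloor$ times if both are positive, and at least $m\lceil m\vartheta\rceil$ times if both are negative.
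\end{enumerate}
In the next two lemmas the complex structure on $\xi$ may be any compatible one.

\begin{lemma}\label{L:ends}
Consider a finite energy holomorphic curve in $\R\times S$ without constant components. Suppose its positive ends cover $\gamma_1$ with total multiplicity $q$, and its negative ends cover $\gamma_2$ with total multiplicity $p$. Then it is connected, has one end of each sign, and is disjoint from $\R\times(\gamma_1\cup\gamma_2)$.
\end{lemma}

\begin{proof}
No component lies in $\R\times\gamma_i$, since it would have ends of both signs at $\gamma_i$. So the intersection numbers $I_i$ of the curve with $\R\times\gamma_i$ are nonnegative, and vanish only if there are no intersections.

Let the positive ends have multiplicities $q_l$ and link $\gamma_1$ exactly $m_l$ times. Let the negative ends have multiplicities $p_l$ and link $\gamma_2$ exactly $n_l$ times. Computing intersection numbers as differences of linking numbers,
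\[
I_1=\sum m_l-p,\qquad I_2=q-\sum n_l .
\]
By (W1) we have $q_l\alpha-m_l>0$ and $n_l\alpha-p_l>0$. Therefore
\begin{align*}
\sum\{q_l\alpha\}&\le\sum(q_l\alpha-m_l)=\{q\alpha\}-I_1,\\
\sum\{n_l\alpha\}&\le\sum(n_l\alpha-p_l)=\{q\alpha\}-I_2\alpha .
\end{align*}
All $q_l$ and $n_l$ lie between $1$ and $q$. Since $q$ is a record, each term on the left is at least $\{q\alpha\}$. So each sum has one term, and $I_1=I_2=0$. Every component has a positive end, so the curve is connected.
\end{proof}

\begin{lemma}\label{L:compact}
Let $j_n\to j$ in $C^\infty$, and let $u_n$ be holomorphic cylinders for $(\lambda',j_n)$ with positive end $\gamma_1^q$ and negative end $\gamma_2^p$. After translations in the domain and in $\sigma$, a subsequence converges in $C^\infty_{\rm loc}$ to an element of $\M(\lambda',q)$, and the $S$-components converge uniformly.
\end{lemma}

\begin{proof}
By \cite{BEHWZ} a subsequence converges to a stable holomorphic building. It suffices to show that the building is a single cylinder.

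The orbits between two consecutive levels have total action in $[pb,qa]$. They are therefore covers of $\gamma_1$ and $\gamma_2$. By \eqref{E:gap} and irrationality, they either cover $\gamma_1$ with total multiplicity $q$ or cover $\gamma_2$ with total multiplicity $p$. So exactly one level has positive $d\lambda'$-energy, and lemma \ref{L:ends} applies to its nonconstant part. All other nonconstant components cover trivial cylinders.

Thus every nonconstant component has at least two punctures. After removing punctures and nodes, all components have Euler characteristic at most $0$, and by stability the constant ones have negative Euler characteristic. The sum is the Euler characteristic of a cylinder, which is $0$. So there are no nodes and all components are cylinders. Any further level would be a trivial cylinder, which stability excludes.
\end{proof}

We can now show that $\M(\lambda',q)$ is nonempty. Take a generic complex structure on $\xi$ close to $j$. By theorem \ref{T:known}(b) and (H4), the only ECH generator of action less than $L$ in degree $2k$ is $\gamma_1$ with multiplicity $q$. The only one in degree $2k-2$ is $\gamma_2$ with multiplicity $p$. Since $c_k(\lambda')<L$, the first represents $\omega_k$. By (H1) and (H3), its image under $U$ is the second.

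The two generators have no orbit in common. So by (H3) they are joined by an embedded curve of index $2$. By lemma \ref{L:ends} it is connected and has two ends. If its genus is $g$, then by \eqref{E:CZ} its index is $2g+2$. So it is a cylinder. Letting the generic structure tend to $j$, lemma \ref{L:compact} gives an element of $\M(\lambda',q)$.

The compactness statement of theorem \ref{T:foliation} also follows from lemma \ref{L:compact}, and the energy identity is Stokes' theorem. By lemma \ref{L:ends} each $v$ takes values in $S^\circ$. So the linking numbers of $v(s,\cdot)$ with $\gamma_1$ and $\gamma_2$ do not depend on $s$. Letting $s\to-\infty$ and $s\to+\infty$ respectively shows that they equal $p$ and $q$.

\subsection{To a foliation}
Let $u=(\sigma,v)\in\M(\lambda',q)$. It is a simple curve, since $p$ and $q$ are coprime.

By \cite{HWZ2}, the zeros of $\Pi v_s$ count positively, and their number is the difference of its winding numbers at the two ends in a global trivialization. The winding number is at most $\lfloor\CZ/2\rfloor$ at the positive end and at least $\lceil\CZ/2\rceil$ at the negative end. By \eqref{E:CZ} both bounds equal $p+q$. So $\Pi v_s$ has no zeros, and $v$ is an immersion.

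Consider two solutions with different images in $\R\times S$. Their intersection number is the linking number of their positive ends minus that of their negative ends. By (W2) this is at most
\[
q\lfloor q\alpha\rfloor-p\lceil p/\alpha\rceil=qp-pq=0 .
\]
So the images are disjoint. In particular $u$ is disjoint from its nontrivial translates in $\sigma$. It also has no double points, since by positivity of intersections a double point would persist as an intersection with a small translate. Hence $v$ is injective, and any two of the maps $v$ have equal or disjoint images.

The curve $u$ is immersed, has genus $0$ and index $2$, and both its ends have odd Conley--Zehnder index. Its normal Chern number is therefore $0$. By automatic transversality \cite{HWZ3,We}, such a curve is regular for every $J$, and nonzero elements of the kernel of its normal Cauchy--Riemann operator vanish nowhere. So the unparametrized curves form a smooth surface, and the evaluation map from the universal curve to $\R\times S^\circ$ is a local diffeomorphism.

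We have just seen that this map is injective. Its image is invariant under translation in $\sigma$, and is closed by the compactness statement. As $S^\circ$ is connected, the curves form a smooth translation invariant foliation of $\R\times S^\circ$. The leaves are nowhere tangent to $\partial_\sigma$, so they project to the leaves of a smooth foliation of $S^\circ$. This foliation is $G$-invariant because $J$ is. This proves theorem \ref{T:foliation}.\qed

\appendix
\section{}

\subsection{Two inequalities}\label{S:ineq}

\begin{proof}[Proof of lemma \ref{L:mean}]
This is the usual argument behind the similarity principle. By scaling we may take $r=1$. Let $\varphi=\dbar\zeta/\zeta$ where $\zeta\ne0$, and $\varphi=0$ elsewhere. Then $|\varphi|\le K$ and $\dbar\zeta=\varphi\zeta$. The Cauchy transform
\[
g(w)=\frac1\pi\int_{B_1}\frac{\varphi(w')}{w-w'}\,ds'dt'
\]
lies in $W^{1,4}(B_1)$ and satisfies $\dbar g=\varphi$ and $|g|\le2K$. So $e^{-g}\zeta$ is holomorphic. The mean value inequality for $|e^{-g}\zeta|^2$ gives the claim.
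\end{proof}

\begin{proof}[Proof of lemma \ref{L:interp}]
The function $\Gamma(w)=T^{-1}\coth(\pi w/T)$ is a fundamental solution of $\dbar$ on $\C/iT\Z$. There is an absolute constant $c'$ such that
\[
|\Gamma(w)|\le c'\big(|w|^{-1}+T^{-1}\big)\qquad\text{for }|\operatorname{Im}w|\le T/2 .
\]
Put $h_1=\Gamma*\dbar h$. Splitting the integral at distance $r$ from the pole gives
\[
\|h_1\|_{L^\infty}\le c'\Big(2\pi r\|\dbar h\|_{L^\infty}+\big(r^{-1}+T^{-1}\big)\|\dbar h\|_{L^1}\Big)
\]
for every $r>0$. The function $h-h_1$ is bounded and holomorphic on the cylinder, hence constant. Since $1$ is a limit of values of $h$, it follows that $\|h-1\|_{L^\infty}\le2\|h_1\|_{L^\infty}$. Now take the infimum over $r$.
\end{proof}

\subsection{Coordinates near the closed orbits}\label{S:normal}

\begin{proof}[Proof of lemma \ref{L:normal}]
We treat $\gamma_1$; the other orbit is symmetric. Its image in $Y$ is an irrationally elliptic orbit of period $a'=a/|G|$. So there is a symplectic trivialization of $\xi$ along it in which the linearized flow is $z\mapsto e^{i\omega t}z$, for some $\omega\in\R$. On $\R/a'\Z\times\C$, with coordinates $x$ and $z=|z|e^{i\varphi}$, consider
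\[
\lambda_\omega=dx+\tfrac12|z|^2(d\varphi-\omega\,dx).
\]
Its Reeb field is $\partial_x+\omega\partial_\varphi$.

The neighborhood theorem for transverse knots gives coordinates near the orbit in which $\lambda=g\lambda_\omega$ and the orbit is $t\mapsto(t,0)$. We may arrange that they induce the chosen trivialization. Indeed its homotopy class can be prescribed, and one can then correct by a contact isotopy whose Hamiltonian is quadratic in $z$.

On the core $g=1$. The Reeb field of $\lambda$ is the contact vector field with $\lambda_\omega$-Hamiltonian $1/g$. It is tangent to the core, so $dg=0$ there. Its linearization on $\xi$ along the core differs from that of $\partial_x+\omega\partial_\varphi$ by the linear Hamiltonian field of the normal Hessian of $1/g$. The two linearized flows agree, so this Hessian vanishes.

Now lift to $S$. Since the preimage of the orbit is connected, $x$ ranges over $\R/a\Z$ and $G$ acts by translating $x$. Replace $z$ by $e^{2\pi imx/a}z$, with $m\in\Z$ chosen so that the coordinate framing is the Seifert framing. This only changes the value of $\omega$, and $G$ now acts by translations of $(x,\varphi)$. By theorem \ref{T:known}(b), the rotation number $\omega a/2\pi$ equals $a/b$. So $\omega=2\pi/b$, and the substitution $\rho=\pi|z|^2/b$, $y=b\varphi/2\pi$ turns $\lambda_\omega$ into $\lambda_0$. Properties (i), (ii) and (iii) follow.
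\end{proof}

\end{document}
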